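\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\Sp{\mathbb{S}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Op{\operatorname{Op}_h}
\renewcommand\Im{\operatorname{Im}}
\begin{document}

\title{Lower bounds of Courant's order for the number of nodal domains of generic metrics in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the nodal domains of Laplace eigenfunctions for a Baire generic $C^k$ metric, $k\geq 2$, on an arbitrary closed manifold of dimension $d$. Nothing is assumed about the geodesic flow; in particular, the curvature may be negative.

For $d\geq 2k^2$, we show that a subsequence of eigenfunctions converges locally to Berry's random wave. Along this subsequence the $j$-th eigenfunction has at least $c_dj$ nodal domains, which is the order of Courant's upper bound. For $d\geq 2k$, we obtain at least $j^{1-2k/d+\epsilon}$ nodal domains for infinitely many $j$, with $\epsilon=\epsilon(k,d)>0$.
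\end{abstract}

\section{Introduction}
Let $(X,g)$ be a closed connected Riemannian manifold of dimension $d$. We write $(\varphi_j)_{j\geq1}$ for an orthogonal basis of real eigenfunctions, ordered by eigenvalue:
\[
-\Delta_g\varphi_j=\lambda_j^2\varphi_j,\qquad \|\varphi_j\|_{L^2}^2=\Vol(X).
\]
Courant's theorem \cite{CH} bounds the number $\mathcal N_j$ of connected components of $\{\varphi_j\neq0\}$:
\begin{equation}\label{courant}
\mathcal N_j\leq j.
\end{equation}
Stern's examples \cite{Stern} show that $\mathcal N_j$ can stay bounded along a subsequence. Still, one expects (\ref{courant}) to give the right order for a generic metric. This expectation motivates Ingremeau's paper \cite{Ing16}, which proves an analogue for sums of two distorted plane waves on surfaces of infinite area.

On closed manifolds much less is known. Zelditch \cite[\S5]{Zel} asks whether a metric, possibly a generic one, has any sequence of eigenfunctions with $\mathcal N_j\to\infty$. Positive results exist on the flat two-torus \cite{Bou,BW}, and on certain negatively curved surfaces with a reflection \cite{GRS,JZ16,JJ}. The latter count sign changes along the fixed curve and apply Euler's formula, so they depend both on the symmetry and on the dimension. In dimension three, there are metrics for which almost all eigenfunctions have only two nodal domains \cite{JZ18}.

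\subsubsection*{Local limits of eigenfunctions}
Berry \cite{Berry} predicted that chaotic eigenfunctions resemble the centred Gaussian field on $\R^d$ with covariance $\Gamma(|y-y'|)$, where
\[
\Gamma(|y|)=\frac1{|\Sp^{d-1}|}\int_{\Sp^{d-1}}e^{iy\cdot\theta}\,d\theta .
\]
Let $\mu_B$ be the law of this field on $C(\R^d)$, with the topology of locally uniform convergence. We use the formulation of Berry's prediction given in \cite{Ing17,ABL}. Choose $x\in X$ and a linear isometry $\iota:\R^d\to T_xX$ uniformly at random. The \emph{local measure} of $u\in C(X)$ at frequency $\lambda$ is the law of the function
\[
y\longmapsto u\big(\exp_x(\iota y/\lambda)\big).
\]
The local measure of $\varphi_j$ is always taken at frequency $\lambda_j$.

For $f\in C(\R^d)$, let $n_R(f)$ count the nodal domains of $f$ whose closure lies in the ball $B_R$ of radius $R$. Nazarov and Sodin \cite{NS} proved that the limit
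\[
\nu_d=\lim_{R\to\infty}\frac1{|B_R|}\int n_R\,d\mu_B
\]
exists and is positive. Set $\gamma_d=(2\pi)^d\nu_d/|B_1|$. This is the value of $\lim\mathcal N_j/j$ predicted by the random wave model (see \cite{BS} for surfaces).

\subsubsection*{Generic metrics}
Fix an integer $k\geq2$. We denote by $\mathcal G^k$ either the space of all $C^k$ metrics on $X$, or a conformal class $\{e^fg_0;\ f\in C^k(X)\}$ with $g_0$ smooth. Both are Baire spaces for the $C^k$ topology, in which smooth metrics are dense. A property is \emph{generic} if it holds on a countable intersection of dense open subsets of $\mathcal G^k$.

\subsubsection*{Main theorems}
\begin{theorem}\label{main}
Let $X$ be a closed connected manifold of dimension $d\geq2k^2$. For a generic $g\in\mathcal G^k$, there is a sequence of simple eigenvalues $\lambda_{j_n}^2\to\infty$ such that the local measures of $\varphi_{j_n}$ converge weakly to $\mu_B$, and
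\[
\liminf_{n\to\infty}\frac{\mathcal N_{j_n}}{j_n}\geq\gamma_d>0.
\]
\end{theorem}

In a wider range of dimensions, the growth is still polynomial.

\begin{theorem}\label{second}
Let $X$ be a closed connected manifold of dimension $d\geq2k$, and let
\[
\alpha<1-\frac{2k}d+\frac{2k-1}{d^2}.
\]
For a generic $g\in\mathcal G^k$, infinitely many simple eigenvalues satisfy $\mathcal N_j\geq j^\alpha$.
\end{theorem}

Thus, for generic $C^2$ metrics, Zelditch's question has a positive answer on every closed manifold of dimension at least four, and (\ref{courant}) has the right order in dimension at least eight. Negative sectional curvature is an open condition in $\mathcal G^k$, so both theorems apply to generic negatively curved metrics.

The theorems concern subsequences, and the regularity they allow is limited by the dimension. The corresponding questions in the $C^\infty$ topology are not settled here.

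\subsubsection*{Idea of proof and organisation of the paper}
By Baire's theorem, it suffices to perturb a given smooth metric so as to produce one good eigenfunction, of very large frequency $1/h$. In section \ref{seccrit}, we show that a $C^k$-small perturbation turns a quasimode of accuracy $o(h^k)$ into an eigenfunction, provided the quasimode is not too small on any ball of radius comparable to $h$.

For Theorem \ref{main}, the quasimode is a random combination of eigenfunctions whose frequencies lie in a window of width $o(h^{k-1})$. Its covariance involves times longer than $h^{1-k}$, whereas the dynamical approach to generic Weyl laws \cite{CG} works on logarithmic time scales. In section \ref{secmain}, we reach these times by adding a random potential and taking the Fourier transform \emph{in the random parameters}. A wave which has crossed a thin tube oscillates quickly in the parameters attached to that tube, and in time $T$ it can cross only about $T$ tubes. Waves emitted into different tubes are therefore almost orthogonal as random variables, whatever happens to them later.

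Theorem \ref{second} is proved in section \ref{secsecond}, by focusing waves at the places where a given eigenfunction is smallest.

Several ingredients have precedents. The scheme of correcting a Gaussian quasimode by a change of metric, making the eigenvalue simple, and passing to a limit appears in OpenAI's counterexamples to Yau's nodal upper bound \cite{OAI}, as does a coercive equation for a conformal factor. That work starts from explicit eigenfunctions of special metrics, and uses quasimodes of arbitrarily high accuracy whose first jet does not vanish. Random potentials like ours were used in negative curvature by Ingremeau and Vogel \cite{IV23}; see also \cite{IV24}. The passage from local limits to nodal counts follows \cite{NS,Ing17}, and the radial barriers of section \ref{secsecond} are those of Nazarov and Sodin.

\section{A criterion for a quasimode to become an eigenfunction}\label{seccrit}
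\subsection{Statement of the criterion}
In the constructions below, $g$ is a fixed smooth metric, $\Delta=\Delta_g$, $d\geq4$, and $h\to0$, possibly along a sequence. Constants may depend on $g$ and $k$. We use the standard semiclassical calculus \cite[Chapters 4 and 14]{Zw}.

\begin{theorem}\label{crit}
Fix $R\geq1$. Let $u_h,q_h$ be smooth real functions and let $a_h>0$. Suppose that
\begin{enumerate}
\item[(i)] $\|q_h\|_{C^k}\to0$ and $\|q_h\|_\infty\|u_h\|_\infty=o(a_h)$;
\item[(ii)] $\sup_{B(x,Rh)}|u_h|\geq a_h$ for every $x\in X$;
\item[(iii)] $\|(-h^2\Delta+q_h-1)u_h\|_\infty=o(h^ka_h)$.
\end{enumerate}
Then, for small $h$, there are smooth metrics $g_h$, conformal to $g$ and converging to $g$ in $C^k$, for which $h^{-2}$ is a simple eigenvalue. It has an eigenfunction $\tilde u_h$ such that, uniformly in $x$,
\begin{equation}\label{close}
|\tilde u_h(x)-u_h(x)|\leq o(1)\Big(a_h+\sup_{B(x,2h)}|u_h|\Big).
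\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{crit}}
The main step is to correct the equation by a potential. This is done by the following proposition, proved in the next subsection.

\begin{proposition}\label{pot}
For every $R\geq1$ there are $C,h_0,\tau_0>0$ with the following property. Let $h<h_0$ and $\tau<\tau_0$, let $u,q$ be smooth and real, and put $P=-h^2\Delta+q-1$. Suppose that
\[
\|q\|_{C^k}\leq1,\qquad\|q\|_\infty\|u\|_\infty\leq\tau_0,\qquad\inf_x\sup_{B(x,Rh)}|u|\geq1,\qquad\|Pu\|_\infty\leq\tau .
\]
Then there are smooth real functions $w,q'$ such that $(P+q')(u+w)=0$ and
\[
\|q'\|_{C^k}\leq C\tau h^{-k},\qquad|w(x)|\leq C\tau\Big(1+\sup_{B(x,2h)}|u|\Big).
\]
\end{proposition}

\begin{proof}[Proof that Proposition \ref{pot} implies Theorem \ref{crit}]
Apply the proposition to $u_h/a_h$. We obtain a potential $q$ with $\|q\|_{C^k}\to0$, and a non-zero function $U$ in the kernel of $P=-h^2\Delta+q-1$, which is close to $u_h$ in the sense of (\ref{close}).

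\paragraph{Making the kernel one-dimensional}
Suppose that a real $v\in\ker P$ is not a multiple of $U$. On $\{U\neq0\}$, a computation gives
\[
P(v^2/U)=-2h^2U|\nabla(v/U)|^2 .
\]
By unique continuation this is not identically zero. Choose $\chi\in C_c^\infty(\{U\neq0\})$ with $\int(P\chi)\,v^2/U\neq0$. For small $s$, the operator
\[
P_s=P-s\frac{P\chi}{U+s\chi}
\]
annihilates $U+s\chi$. We claim that $\dim\ker P_s<\dim\ker P$ for small $s\neq0$. Otherwise, continuity of the spectral projector gives $v_s\in\ker P_s$ converging to $v$ along a sequence $s\to0$. Then
\[
0=s^{-1}\langle P_sv_s,v\rangle\longrightarrow-\int(P\chi)\,v^2/U,
\]
a contradiction. After finitely many arbitrarily small changes of $q$ and $U$, we may therefore assume that $\ker P=\R U$.

\paragraph{Replacing the potential by a conformal factor}
Put $\kappa=4/(d-2)$. A function $f/\phi$ is an eigenfunction of the metric $\phi^\kappa g$, with eigenvalue $h^{-2}$, if and only if $-h^2\Delta f+h^2(\Delta\phi/\phi)f=\phi^\kappa f$. This is the equation $Pf=0$ provided that $h^2\Delta\phi=\phi(\phi^\kappa-1+q)$. With $\phi=1+\psi$, the last condition reads
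\[
\psi=-(\kappa-h^2\Delta)^{-1}\big(q(1+\psi)+N(\psi)\big),
\]
where $N(\psi)=(1+\psi)((1+\psi)^\kappa-1)-\kappa\psi$ vanishes to second order at $0$. The heat semigroup is uniformly bounded on $C^k(X)$, hence so is
\[
(\kappa-h^2\Delta)^{-1}=\int_0^\infty e^{-\kappa s}e^{sh^2\Delta}\,ds .
\]
The contraction principle gives a solution with $\|\psi\|_{C^k}\leq C\|q\|_{C^k}$, which is smooth by elliptic regularity. Take $g_h=\phi^\kappa g$ and $\tilde u_h=U/\phi$.
\end{proof}

\subsection{Proof of Proposition \ref{pot}}
One would like to take $q'=-Pu/u$, but $u$ has zeros. We will move the error into small balls where $u$ is large. Only the frequencies close to $1/h$ obstruct this, and they can be matched by prescribing finitely many moments in each ball.

\begin{proof}
We work in the metric $h^{-2}g$, so that $P=-\Delta+q-1$. These metrics have uniformly bounded geometry, and their balls of radius $\varrho$ have volume $O(\varrho^d)$. A large integer $J$ and then a small number $c>0$ will be chosen below. Put $M=d+J+k$.

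\paragraph{Step 1: choosing the balls}
Take a maximal $6R$-separated set $(z_i)$, and a partition of $X$ into measurable sets $Q_i\subset B(z_i,6R)$. Let $x_i$ maximise
\[
|u(x)|\big(2-\dist(x,z_i)/R\big)^M
\]
on $\overline B(z_i,2R)$. Write $m_i=|u(x_i)|$ and $\ell_i=2-\dist(x_i,z_i)/R\in(0,2]$. The hypothesis gives $m_i\ell_i^M\geq1$.

On $B(x_i,\ell_i/2)$, maximality gives $|u|\leq2^Mm_i$, and hence $|\Delta u|\leq C_Jm_i$. The interior gradient estimate gives $|\nabla u|\leq C_Jm_i/\ell_i$ on $B(x_i,\ell_i/4)$. Set $\rho_i=c\ell_i$. If $c$ is small in terms of $J$, then
\begin{equation}\label{balls}
m_i/2\leq|u|\leq2m_i\ \text{ on }B(x_i,2\rho_i)\subset B(z_i,2R),\qquad\rho_i^{-M}\leq c^{-M}m_i .
\end{equation}

\paragraph{Step 2: matching moments}
For multi-indices $|\beta|<J$, fix real $\psi_\beta\in C_c^\infty(B_1)$ with $\int y^{\beta'}\psi_\beta=\delta_{\beta\beta'}$ for all $|\beta'|<J$. In normal coordinates at $x_i$, define $T_if$ by
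\[
T_if\,d\Vol=\sum_{|\beta|<J}\Big(\int_{Q_i}y^\beta f\,d\Vol\Big)\rho_i^{-d-|\beta|}\psi_\beta(y/\rho_i)\,dy,
\]
and let $T=\sum_iT_i$. The function $T_if$ is supported in $B(x_i,\rho_i)$, has the same moments of order $<J$ as $1_{Q_i}f$, and has $L^1$ norm at most $C_J\rho_i^{1-J}\|f\|_\infty$. For $\|f\|_\infty\leq1$ and smooth $\chi$, the definition and Taylor's formula at $x_i$ give
\begin{align}
|\nabla^lT_if|&\leq C_J\rho_i^{-d-J-l}\qquad(0\leq l\leq k),\label{Ta}\\
\Big|\int\chi\,T_if\Big|&\leq C_J\|\chi\|_{C^J(B(x_i,\rho_i))},\label{Tb}\\
\Big|\int\chi\,(T_if-1_{Q_i}f)\Big|&\leq\Big(C\frac{(8R)^J}{J!}+C_Jc\Big)\sup_{B(x_i,8R)}|\nabla^J\chi|.\label{Tc}
\end{align}

Fix real $\sigma,\tilde\sigma\in C_c^\infty((0,4))$ with $\sigma=1$ near $1$ and $\sigma\tilde\sigma=\sigma$. Let $S=\sigma(-\Delta)$ and $\tilde S=\tilde\sigma(-\Delta)$. Before rescaling, $\nabla^J\tilde S$ is a semiclassical pseudodifferential operator with principal symbol $(i\xi)^{\otimes J}\tilde\sigma(|\xi|^2)$. The $\xi$-derivatives of this symbol of order at most $d+1$ are bounded by $C^J$, with $C$ independent of $J$. The symmetric kernel of $\tilde S$ therefore satisfies
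\[
|\nabla_y^J\tilde S(x,y)|\leq(C^J+C_Jh)\big(1+\dist(x,y)\big)^{-d-1}.
\]
Insert this in (\ref{Tc}) and sum over $i$. Choosing first $J$ large, then $c$ and $h_0$ small, we obtain
\begin{equation}\label{neumann}
\|\tilde S(T-1)\|_{L^\infty\to L^\infty}\leq1/2 .
\end{equation}
From now on $J$ and $c$ are fixed.

\paragraph{Step 3: moving the error}
Given $F\in L^\infty$, use (\ref{neumann}) to solve $f+\tilde S(T-1)f=F$, and put $G=Tf$. Applying $S$ gives $SG=SF$. With $b(s)=(1-\sigma(s))/(s-1)$, the function $WF:=b(-\Delta)(G-F)$ thus solves
\[
(-\Delta-1)WF=G-F .
\]
Before rescaling, $b(-\Delta)$ is a semiclassical operator of order $-2$. So it is uniformly bounded on $L^\infty$, and its kernel decays rapidly, with all its derivatives, in the region $\dist(x,y)\geq1$. To estimate $WF(x)$, use (\ref{Tb}) when $\dist(x,x_i)>2$, and (\ref{Ta}) with (\ref{balls}) for the boundedly many other indices. This gives
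\begin{equation}\label{Wbound}
|WF(x)|\leq C\|F\|_\infty\Big(1+\sum_{\dist(x,x_i)\leq2}m_i\Big).
\end{equation}
In particular the linear operator $W$ has norm at most $C\|u\|_\infty$. If $\tau_0$ is small, we can solve $F=Pu+qWF$ with $\|F\|_\infty\leq2\tau$. Then $w=WF$ satisfies the required bound, and
\[
P(u+w)=G .
\]
Since $G$ is smooth, so is $w$.

On $B(x_i,2\rho_i)$, only the index $i$ occurs in (\ref{Wbound}). Hence $m_i/4\leq|u+w|\leq3m_i$ there, if $\tau_0$ is small. By (\ref{Ta}) and (\ref{balls}), we have $|\nabla^lG|\leq C\tau m_i\rho_i^{k-l}$ on this ball for $l\leq k$. Interior elliptic estimates then give $|\nabla^l(u+w)|\leq Cm_i\rho_i^{-l}$ on $B(x_i,\rho_i)$ for $l\leq k$.

Define $q'=-G/(u+w)$ on the balls $B(x_i,\rho_i)$, and $q'=0$ elsewhere. This function is smooth, and its derivatives of order at most $k$ are $O(\tau)$. Returning to the metric $g$ costs a factor $h^{-k}$.
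\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}
\subsection{A Weyl law in a narrow window}
Since $d\geq2k^2>(2k-1)(k+\frac12)$, we can fix $\delta>0$ and $0<\epsilon\leq1$ with
\begin{equation}\label{param}
\delta\,(k+\tfrac12)<1,\qquad\delta d\geq2k-1+4\epsilon .
\end{equation}
Note that $\delta<2/5$. We set
\[
r=h^\delta,\qquad\eta=h^{k-1+\epsilon},\qquad\eta_1=h^{k-1+\epsilon/2},\qquad H_0=\frac{-h^2\Delta-1}{2h},\qquad c_0=\frac{|\Sp^{d-1}|}{(2\pi)^d}.
\]

\begin{proposition}\label{weyl}
For small $h$ there is a smooth real function $V$, depending on $h$, such that
\begin{equation}\label{Vbound}
|\nabla^lV|\leq C_l|\log h|^2\,r^{-1/2-l}\qquad(l\geq0),
\end{equation}
and such that the following holds. For each fixed $R$, the kernel of $\Pi=1_{[-\eta_1,\eta_1]}(H_0+V)$ satisfies, uniformly for $\dist(x,y)\leq Rh$,
\[
\Pi(x,y)=2c_0\eta_1h^{1-d}\Big(\Gamma\big(\dist(x,y)/h\big)+o(1)\Big).
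\]
\end{proposition}

We record two consequences of ellipticity. Let $\psi\in C_c^\infty((1/4,4))$ be real and equal to $1$ near $1$. For every real $V$ satisfying (\ref{Vbound}), and every $s\geq0$,
\begin{equation}\label{ell}
\|\Pi\|_{L^2\to H_h^s}\leq C_s,\qquad\|(1-\psi(-h^2\Delta))\Pi\|_{L^2\to H_h^s}=O(h^\infty).
\end{equation}
Both come from the identity $(-h^2\Delta-1)\Pi=2h\Pi(H_0+V)\Pi-2hV\Pi$, in which $hV$ has norm $O(h^{4/5})$ on each semiclassical Sobolev space. The first bound follows by induction on $s$. For the second, apply the identity to a sequence of nested cutoffs, gaining $h^{4/5}$ each time.

\subsection{From Proposition \ref{weyl} to Theorem \ref{main}}
\begin{proof}
Let $g\in\mathcal G^k$ be smooth, and take $V$ as in the proposition. Let $\phi_1,\dots,\phi_n$ be a real orthonormal basis of the range of $\Pi$. Then $n\sim2c_0\eta_1h^{1-d}\Vol(X)\to\infty$. With independent standard Gaussian variables $\zeta_l$, put
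\[
u=\Big(\frac{\Vol(X)}n\Big)^{1/2}\sum_{l=1}^n\zeta_l\phi_l .
\]
Its covariance is $\Gamma(\dist(x,y)/h)+o(1)$ when $\dist(x,y)=O(h)$.

\subsubsection*{Checking the hypotheses of the criterion}
At each point, $u$ has bounded variance, and $(H_0+V)u$ has variance $O(\eta_1^2)$. By (\ref{ell}), both functions have Lipschitz constant at most $h^{-C}|\zeta|$. A union bound over a net of polynomial size shows that, with probability tending to one,
\[
\|u\|_\infty\leq|\log h|,\qquad\|(H_0+V)u\|_\infty\leq\eta_1|\log h| .
\]

Fix distinct points $y_1,\dots,y_J$ of $B_{1/2}$ on a line through the origin. A non-trivial sum $\sum_lc_le^{iy_l\cdot\theta}$ cannot vanish on the whole sphere, so
\begin{equation}\label{posdef}
\big(\Gamma(|y_l-y_{l'}|)\big)_{l,l'\leq J}\ \text{ is positive definite.}
\end{equation}
For $z\in X$ and a frame $\iota$ at $z$, the vector $(u(\exp_z(h\iota y_l)))_{l\leq J}$ therefore has a uniformly bounded density when $h$ is small. Put $a=h^{\epsilon/8}$. The probability that $|u|<a$ throughout $B(z,h/2)$ is $O(a^J)$. Take $J>8d/\epsilon$ and sum over an $h/2$-net. With probability tending to one, $\sup_{B(x,h)}|u|\geq a$ for every $x$.

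Let $q=2hV$. By (\ref{param}) and (\ref{Vbound}), we have $\|q\|_{C^k}\to0$ and $\|q\|_\infty=O(h^{4/5})$. Moreover,
\[
\|(-h^2\Delta+q-1)u\|_\infty\leq2h\eta_1|\log h|=o(h^ka).
\]
These are the three hypotheses of Theorem \ref{crit}.

\subsubsection*{The local measure of the quasimode}
We use a second moment argument; see \cite{Gass} for a related result in wider windows. First, $\|u\|_{L^2}^2\to\Vol(X)$ in probability. By (\ref{ell}) and Sobolev's inequality, $\|f\|_{C^1(B_R)}^2$ has mean at most $C_R\|u\|_{L^2}^2$ under the local measure $\mu_h$ of $u$ at frequency $1/h$. This gives tightness.

Let $\Phi(f)$ be a bounded continuous function of finitely many values of $f$. Convergence of the covariance gives $\E\int\Phi\,d\mu_h\to\int\Phi\,d\mu_B$. To compute the variance, take two independent pairs $(x,\iota)$. For fixed $y$, the point $\exp_x(h\iota y)$ is uniformly distributed, by Liouville's theorem. The covariance of $u$ has mean square $1/n$ over $X\times X$. Hence the covariances between the two samples tend to zero in mean square, and the variance of $\int\Phi\,d\mu_h$ tends to zero.

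Countably many such $\Phi$ determine a measure. We may thus fix realisations $u_h$ satisfying the hypotheses of Theorem \ref{crit}, with $\|u_h\|_{L^2}^2\to\Vol(X)$ and $\mu_h\to\mu_B$.

Let $g_h$ and $\tilde u_h$ be given by that theorem. By (\ref{close}) and the above bound on local $C^1$ norms, $\tilde u_h$ has the same limiting norm and local measure as $u_h$. Replacing $g$ by $g_h$ changes the volume density by $o(1)$ and moves the points $\exp_x(h\iota y)$ by $o(h)$, locally uniformly in $y$. By tightness, this does not affect the limit either.

\subsubsection*{End of the proof of Theorem \ref{main}}
Let $\mathcal O_N\subset\mathcal G^k$ be the set of metrics having a simple eigenvalue larger than $N$, with a normalised eigenfunction whose local measure is at L\'evy--Prokhorov distance less than $1/N$ from $\mu_B$. Simple eigenvalues, their eigenfunctions and the exponential map depend continuously on the metric in $C^2$. So $\mathcal O_N$ is open, and we have just shown that it is dense. Every $g\in\bigcap_N\mathcal O_N$ has a sequence of simple eigenvalues whose local measures $\mu_n$ converge to $\mu_B$. The signs of the eigenfunctions are irrelevant, since $\mu_B$ is symmetric.

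It remains to count nodal domains. For $\mu_B$-almost every $f$, the function $f$ is smooth and $0$ is a regular value \cite{NS}. Its bounded nodal domains then survive uniformly small perturbations, so $n_R$ is lower semicontinuous at $f$. It follows that
\[
\liminf_n\int n_R\,d\mu_n\geq\int n_R\,d\mu_B .
\]
A nodal domain of $\varphi_{j_n}$ contributes to the left-hand side only when $x$ lies within $R/\lambda_{j_n}$ of a given point of that domain. Therefore
\[
\int n_R\,d\mu_n\leq(1+o(1))\,\frac{|B_R|\,\mathcal N_{j_n}}{\lambda_{j_n}^d\Vol(X)} .
\]
Let $n\to\infty$ and then $R\to\infty$. The result follows from Weyl's law $j\sim(2\pi)^{-d}|B_1|\Vol(X)\lambda_j^d$.
\end{proof}

\subsection{Proof of Proposition \ref{weyl}}
\subsubsection*{The random potential}
Take a non-negative partition of unity $(\chi_a)$ subordinate to the balls of radius $r$ centred at a maximal $r/2$-separated set, with $|\nabla^l\chi_a|\leq C_lr^{-l}$. Let $L=K|\log h|$, where $K$ is a large constant to be chosen. For a real or complex vector $t=(t_a)$, set
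\[
V_t=Lr^{-1/2}\sum_at_a\chi_a,\qquad H_t=H_0+V_t,\qquad U_t(s)=e^{-isH_t}.
\]
Probabilities refer to independent standard real Gaussian variables $t_a$. The event
\[
\mathcal E=\{\max_a|t_a|\leq|\log h|\}
\]
has probability $1-O(h^\infty)$, and on it $V_t$ satisfies (\ref{Vbound}).

\subsubsection*{Propagation for short times}
Put $e_y=\psi(-h^2\Delta)\delta_y$. This is a real function with $\|e_y\|^2\leq Ch^{-d}$; unmarked norms of functions are $L^2$ norms. In normal coordinates at $y$, and up to $O(h^\infty)$, we have
\[
e_y(x)=(2\pi h)^{-d}\int e^{ix\cdot\xi/h}A(\xi)\,d\xi,
\]
where $A$ is bounded in $C_c^\infty(\{1/2<|\xi|<2\})$.

Split the sphere by a partition of unity into caps of radius $r$, with $r/2$-separated centres $\theta_1,\dots,\theta_m$. Insert this partition in the integral, and cut off to the coordinate chart. We obtain $e_y=\sum_if_i+O(h^\infty)$, where $m\leq Cr^{1-d}$ and, by Plancherel's theorem,
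\begin{equation}\label{bessel}
\Big\|\sum_ic_if_i\Big\|^2\leq Ch^{-d}r^{d-1}\sum_i|c_i|^2 .
\end{equation}
Since $r\gg h^{1/2}$, each $f_i$ is $O(h^\infty)$ outside $B(y,r)$. It is microlocalised in an $O(r)$-neighbourhood of $\Sigma_i=\{(y,\rho\theta_i);\ 1/2\leq\rho\leq2\}$. Fix $s_0>0$ with $10s_0$ smaller than the injectivity radius.

\begin{lemma}\label{short}
There is a constant $C_1$, depending only on $g$, with the following property. Let $V$ be a complex function satisfying (\ref{Vbound}) and $\Im V\leq0$. For $0\leq s\leq3s_0$, the function $e^{-is(H_0+V)}f_i$ is $O(h^\infty)$ in $L^2$ outside the $C_1r$-neighbourhood of $\{\exp_y(s\rho\theta_i);\ 1/2\leq\rho\leq2\}$.
\end{lemma}

\begin{proof}
We use the class $\Psi_\delta$ of operators whose symbols lose a factor $h^{-\delta}$ with each derivative. Commutators in this class gain $h^{1-2\delta}$, and Egorov's theorem holds for compactly microlocalised operators and bounded times \cite[\S3]{DG}.

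Fix $N$. Choose cutoffs $b_0,\dots,b_N$ at scale $r$, supported in a $Cr$-neighbourhood of $\Sigma_i$, such that $\Op(b_j)f_i=f_i+O(h^\infty)$ and $b_j=1$ on an $r/N$-neighbourhood of the support of $b_{j+1}$. Put
\[
B_j(s)=e^{-isH_0}\Op(b_j)e^{isH_0},\qquad f(s)=e^{-is(H_0+V)}f_i .
\]
By Egorov's theorem and the calculus, $[V,B_j]B_{j+1}=O(h^\infty)$ and
\[
\|[V,B_j]\|\leq C|\log h|^2hr^{-5/2}\leq h^{c},
\]
where $c>0$ depends only on $\delta<2/5$. Furthermore,
\[
(i\partial_s-H_0-V)(1-B_j)f=[V,B_j]f .
\]
The evolution is a contraction, so Duhamel's formula gives
\[
\sup_s\|(1-B_j)f\|\leq Ch^c\sup_s\|(1-B_{j+1})f\|+O(h^\infty).
\]
Hence $f=B_0f+O(h^{cN-d})$. The operator $B_0(s)$ is microlocalised on the image of the support of $b_0$ under the geodesic flow. Since $N$ is arbitrary, the lemma follows.
\end{proof}

We draw two consequences for $t\in\mathcal E$. First, for some constant $C_2$,
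\begin{equation}\label{noreturn}
\|U_t(s)f_i\|_{L^2(B(y,2r))}=O(h^\infty)\qquad(C_2r\leq s\leq3s_0).
\end{equation}

For the second, let $\mathcal T_i$ be the $C_1r$-neighbourhood of $\{\exp_y(s\theta_i);\ s_0/2\leq s\leq4s_0\}$. Define a vector $n_i$ in parameter space by $n_{i,a}=r^{1/2}$ if the support of $\chi_a$ meets $\mathcal T_i$, and $n_{i,a}=0$ otherwise. Each tube meets $O(1/r)$ supports, and each support meets $O(1)$ tubes. For any set $\mathcal J$ of indices, the vector $n_{\mathcal J}=\sum_{i\in\mathcal J}n_i$ therefore satisfies
\begin{equation}\label{overlap}
|n_{\mathcal J}|^2\leq C|\mathcal J|,\qquad0\leq V_{n_{\mathcal J}}\leq CL .
\end{equation}
Moreover $V_{n_i}=L$ on $\mathcal T_i$. By Lemma \ref{short}, the function $f(s)=U_{t-in_i}(s)f_i$ satisfies
\[
\frac d{ds}\|f\|^2=-2\langle V_{n_i}f,f\rangle\leq-2L\|f\|^2+O(h^\infty)\qquad(s_0\leq s\leq2s_0).
\]
Thus an imaginary shift of the parameters absorbs the $i$-th wave:
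\begin{equation}\label{absorb}
\|U_{t-in_i}(s)f_i\|\leq h^{Ks_0}\|f_i\|+O(h^\infty)\qquad(s\geq2s_0).
\end{equation}

\subsubsection*{Splitting the resolvent}
Let $|E|\leq1$, $z=E+i\eta$ and $\dist(x,y)\leq r$. For real $t$, write $\mathcal R=(H_t-z)^{-1}$. For every $\sigma>0$,
\[
\mathcal R=i\int_0^\sigma e^{isz}U_t(s)\,ds+e^{i\sigma z}\mathcal R\,U_t(\sigma).
\]
We average this identity over $\sigma\in[2s_0,3s_0]$. With $T=\eta^{-1}|\log h|^2$, define
\[
v_i=\frac1{s_0}\int_{2s_0}^{3s_0}e^{i\sigma z}U_t(\sigma)f_i\,d\sigma,\qquad Y_i(t)=ih^{d-1}\int_0^Te^{isz}\langle U_t(s)v_i,e_x\rangle\,ds,
\]
and $Y_{xy}=\sum_iY_i$. The scalar product is linear in its first argument, so each $Y_i$ is an entire function of $t$. By (\ref{noreturn}), and since $e^{-\eta T}=O(h^\infty)$, we have on $\mathcal E$
\begin{equation}\label{split}
h^{d-1}\langle\mathcal Re_y,e_x\rangle=M_{xy}+Y_{xy}+O(h^\infty),\qquad M_{xy}=ih^{d-1}\int_0^{s_0}e^{isz}\langle U_t(s)e_y,e_x\rangle\,ds .
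\end{equation}

\begin{lemma}\label{mainterm}
For fixed $R$, we have $\Im M_{xy}=\pi c_0\Gamma(\dist(x,y)/h)+o(1)$, uniformly for $t\in\mathcal E$, $|E|\leq1$ and $\dist(x,y)\leq Rh$.
\end{lemma}

\begin{proof}
We use H\"ormander's local Weyl law \cite{Hor}: for $\lambda\asymp1/h$ and $\dist(x,y)\leq Rh$,
\begin{equation}\label{horm}
1_{[0,\lambda]}(\sqrt{-\Delta})(x,y)=c_0\int_0^\lambda s^{d-1}\Gamma\big(s\dist(x,y)\big)\,ds+O(h^{1-d}).
\end{equation}
Let $\vartheta\in C_c^\infty(\R)$ be real, even, and equal to $1$ on $[-C_2,C_2]$. By (\ref{noreturn}) we may insert $\vartheta(s/r)$ in the definition of $M_{xy}$. Dropping the factor $e^{-s\eta}$ then costs $O(r^2\eta/h)=o(1)$. Since $H_t$, $e_x$ and $e_y$ are real,
\begin{equation}\label{smooth}
\Im M_{xy}=\tfrac12rh^{d-1}\langle\hat\vartheta(A_t)e_y,e_x\rangle+o(1),\qquad A_t=r(H_t-E),
\end{equation}
where $\hat\vartheta(a)=\int e^{-isa}\vartheta(s)\,ds$.

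We have $\|A_t-A_0\|\leq r\|V_t\|_\infty=o(1)$. The function $F(a)=(1+a^2)\hat\vartheta(a)$ is Schwartz, so Duhamel's formula gives $\|F(A_t)-F(A_0)\|=o(1)$. By (\ref{horm}), $\|(A_0+i)^{-1}e_x\|^2\leq Ch^{1-d}/r$. By the resolvent identity,
\[
\|(A_t+i)^{-1}e_x-(A_0+i)^{-1}e_x\|\leq o(1)\|(A_0+i)^{-1}e_x\| .
\]
The same bounds hold for $e_y$. Writing $\hat\vartheta(A_t)=(A_t-i)^{-1}F(A_t)(A_t+i)^{-1}$, we see that $A_t$ can be replaced by $A_0$ in (\ref{smooth}).

Now evaluate (\ref{smooth}) using (\ref{horm}). After integration by parts, the remainder contributes $O(r)$. The main term gives the result, because $\int\hat\vartheta=2\pi$.
\end{proof}

\subsubsection*{The contribution of long times}
The next lemma is the heart of the proof. Informally, if $\omega$ is the Fourier variable dual to $t$, then $\omega\cdot n_i/L$ measures the time spent in $\mathcal T_i$. For the term $Y_i$ this time is at least $s_0$, while the total time spent in all the tubes is $O(T)$. So few of the $Y_i$ can share a frequency.

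\begin{lemma}\label{moments}
Let $p\geq1$ be an integer. If $K$ is large enough in terms of $p$, then $\E|Y_{xy}|^{2p}\leq Ch^{\epsilon p}$, uniformly for $|E|\leq1$ and $\dist(x,y)\leq r$.
\end{lemma}

\begin{proof}
For real $t$ and $n$, we have $\|U_{t+in}(s)\|\leq e^{s\sup V_n}$. In particular,
\begin{equation}\label{trivial}
|Y_i(t+in)|\leq h^{-C_3}\exp\big((T+3s_0)\max(\sup V_n,0)\big),
\end{equation}
with $C_3$ independent of $p$ and $K$. Enlarging $C_3$, we also get from (\ref{absorb})
\begin{equation}\label{killed}
|Y_i(t-in_i)|\leq h^{Ks_0-C_3}\qquad(t\in\mathcal E).
\end{equation}

\paragraph{Step 1: localising the frequencies}
Let $\varpi$ be the standard Gaussian density on parameter space. For $I=(i_1,\dots,i_p)$, set $Y_I=Y_{i_1}\cdots Y_{i_p}$. Let $F_I(\omega)$ be the unitary Fourier transform of $\varpi^{1/2}Y_I$, with kernel $e^{it\cdot\omega}$. By (\ref{trivial}) we may shift contours, and Plancherel's theorem gives, for every real vector $n$,
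\begin{equation}\label{shift}
\int e^{2n\cdot\omega}|F_I(\omega)|^2\,d\omega=e^{|n|^2/2}\,\E|Y_I(t+in)|^2 .
\end{equation}

Put $b=Ls_0/2$, so that $e^{2b}=h^{-Ks_0}$. If $i$ occurs in $I$, take $n=-n_i$ in (\ref{shift}). Use (\ref{killed}) for one factor on $\mathcal E$, and (\ref{trivial}) in all other cases. Since $|n_i|\leq C$, this gives
\begin{equation}\label{low}
\int_{\omega\cdot n_i\leq b}|F_I|^2\leq Ch^{Ks_0-2pC_3}.
\end{equation}

Next let $Z(\omega)=\#\{i;\ \omega\cdot n_i>b\}$ and $D=\lceil T|\log h|\rceil$. If $Z(\omega)\geq D$, then $\omega\cdot n_{\mathcal J}\geq Db$ for some set $\mathcal J$ of $D$ indices. Apply (\ref{shift}) to each $n_{\mathcal J}$, and use (\ref{overlap}) and (\ref{trivial}):
\begin{equation}\label{high}
\int_{Z\geq D}|F_I|^2\leq m^D\,h^{Ks_0D}\,e^{CD}\,h^{-2pC_3}\,e^{CpLT}=O(h^\infty).
\end{equation}
The last equality holds as soon as $Ks_0\geq d+2$, because $m\leq h^{-d}$ and $LT\leq KD$.

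\paragraph{Step 2: almost orthogonality}
Let $\Omega_I$ be the set of $\omega$ such that $Z(\omega)<D$ and $\omega\cdot n_i>b$ for every $i$ occurring in $I$. Each $\omega$ lies in at most $D^p$ of these sets. Since $Y_{xy}^p=\sum_IY_I$, the Cauchy--Schwarz inequality gives
\[
\E|Y_{xy}|^{2p}=\Big\|\sum_IF_I\Big\|^2\leq2D^p\sum_I\|F_I\|^2+2\Big(\sum_I\|1_{\Omega_I^c}F_I\|\Big)^2 .
\]
By (\ref{low}) and (\ref{high}), the last term is $O(m^{2p}h^{Ks_0-2pC_3})$. For $K$ large, we deduce that
\begin{equation}\label{square}
\E|Y_{xy}|^{2p}\leq2\,\E\Big(D\sum_i|Y_i|^2\Big)^p+h^{\epsilon p}.
\end{equation}

\paragraph{Step 3: closing the estimate}
Let $t\in\mathcal E$. Suppose that $\sum|c_i|^2=1$, and put $f=\sum c_if_i$. By (\ref{noreturn}) and (\ref{bessel}),
\[
\Big\|\sum_ic_iv_i\Big\|^2\leq C\int_0^{s_0}|\langle U_t(s)f,f\rangle|\,ds\leq Ch^{-d}r^d .
\]
We have $Y_i=h^{d-1}\langle v_i,\mathcal R^*e_x\rangle+O(h^\infty)$. Moreover, (\ref{split}) and Lemma \ref{mainterm} give
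\[
\|\mathcal R^*e_x\|^2=\eta^{-1}\Im\langle\mathcal Re_x,e_x\rangle\leq C\eta^{-1}h^{1-d}(1+|Y_{xx}|).
\]
By duality, it follows that
\[
D\sum_i|Y_i|^2\leq C|\log h|^3\,h^{-1}r^d\eta^{-2}(1+|Y_{xx}|)\leq h^\epsilon(1+|Y_{xx}|).
\]
Here we used $h^{-1}r^d\eta^{-2}\leq h^{2\epsilon}$, which is the second condition in (\ref{param}). The complement of $\mathcal E$ contributes $O(h^\infty)$ to (\ref{square}), by (\ref{trivial}). Hence
\[
\E|Y_{xy}|^{2p}\leq Ch^{\epsilon p}\big(1+\E|Y_{xx}|^{2p}\big).
\]
For $y=x$, the last term can be absorbed in the left-hand side. Substituting the resulting bound proves the lemma for all $y$.
\end{proof}

\subsubsection*{End of the proof of Proposition \ref{weyl}}
For every real $t$, the function $\langle\mathcal Re_y,e_x\rangle$ has Lipschitz constant at most $h^{-C}$ in $(x,y,E)$, with $C$ independent of $K$. It is thus enough to control it on a net of cardinality $h^{-C'}$, with $C'$ also independent of $K$. Choose $p>2C'/\epsilon$, and then $K$ as in Lemma \ref{moments}. By Markov's inequality, there is $t\in\mathcal E$ such that $|Y_{xy}|\leq h^{\epsilon/4}$ at every point of the net. Take $V=V_t$. By (\ref{split}) and Lemma \ref{mainterm},
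\begin{equation}\label{poisson}
\pi^{-1}\Im\langle\mathcal Re_y,e_x\rangle=c_0h^{1-d}\big(\Gamma(\dist(x,y)/h)+o(1)\big)
\end{equation}
uniformly for $|E|\leq1$ and $\dist(x,y)\leq Rh$.

Let $\mu$ be the spectral measure of $H_t$ for the vector $e_x\pm e_y$. Equation (\ref{poisson}) describes its convolution with the Poisson kernel $P_\eta$. In particular, $\mu$ gives mass $O(\eta h^{1-d})$ to each interval of length $\eta$ in $[-1,1]$. Its total mass is $O(h^{-d})$.

For $I=[-\eta_1,\eta_1]$, the function $|P_\eta*1_I-1_I|$ is at most $C\eta/(\eta+\dist(\cdot,\partial I))$, and at most $C\eta\eta_1$ outside $[-1,1]$. Therefore
\[
\Big|\mu(I)-\int_IP_\eta*\mu\Big|\leq C\eta|\log h|h^{1-d}+C\eta\eta_1h^{-d}=o(\eta_1h^{1-d}).
\]
Polarisation now gives the required asymptotics for $\langle\Pi e_y,e_x\rangle$. By (\ref{ell}), this quantity equals $\Pi(x,y)+O(h^\infty)$.\hfill$\square$

\section{Proof of Theorem \ref{second}}\label{secsecond}
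\subsection{Focusing waves}
Let $\rho$ be a real even Schwartz function such that $\hat\rho=1$ on $[-s_1,s_1]$ and $\hat\rho$ is supported in $(-2s_1,2s_1)$, with $s_1$ small. Set
\[
K_z(x)=c_0^{-1}h^{d-1}\rho\big(h^{-1}-\sqrt{-\Delta}\big)(x,z).
\]
The short-time parametrix for the wave equation (see \cite{Hor,CaH} and \cite[Chapters 4 and 5]{Sog}) gives, uniformly in $z$,
\begin{align}
K_z(x)&=\Gamma(\dist(x,z)/h)+o(1)\quad\text{when }\dist(x,z)=O(h),\label{K1}\\
|K_z(x)|&\leq C\big(1+\dist(x,z)/h\big)^{-(d-1)/2},\label{K2}\\
|(h^2\Delta+1)K_z(x)|&\leq Ch^{(d+1)/2}.\label{K3}
\end{align}
For (\ref{K3}), note that applying $h^2\Delta+1$ replaces $\rho(a)$ by $2ha\rho(a)-h^2a^2\rho(a)$. The Fourier transforms of $a\rho(a)$ and $a^2\rho(a)$ are supported in $s_1\leq|s|\leq2s_1$, so the corresponding kernels are $O(h^{-(d-1)/2})$ by \cite[Lemma 5.1.3]{Sog}.

\subsection{From Theorem \ref{crit} to Theorem \ref{second}}
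\begin{proof}
Fix $\gamma$ with $d\alpha<\gamma<(d+1-2k)(d-1)/d$, and let $\epsilon>0$ be small. Let $g\in\mathcal G^k$ be smooth, and let $u_0$ be any eigenfunction, with large eigenvalue $h^{-2}$. Choose $\varrho>0$ with $\Gamma(\varrho)=-\beta<0$, and put $R=\varrho+2$. We set
\[
n=\lfloor h^{-(d+1-2k)+4\epsilon}\rfloor,\qquad p=h^\epsilon n^{-1/d},\qquad\Lambda=h^{-\epsilon/d}.
\]

Take a maximal $h$-separated set $\mathcal Z\subset X$, and write $m(z)=\sup_{B(z,Rh)}|u_0|$. This is positive by unique continuation. Let $\mathcal S\subset\mathcal Z$ consist of $n$ points where $m$ is smallest. Normalise $u_0$ so that $m\leq1$ on $\mathcal S$ and $m\geq1$ on $\mathcal Z\setminus\mathcal S$. By counting points in annuli, any set $\mathcal S'$ of $O(n)$ points of $\mathcal Z$ satisfies
\begin{equation}\label{cross}
\sup_x\sum_{z\in\mathcal S'}\big(1+\dist(x,z)/h\big)^{1-d}\leq Cn^{1/d}.
\end{equation}
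The assertions in the next two steps hold with probability tending to one. As before, bounds uniform in $x$ follow from a union bound over a net of polynomial size.

\paragraph{Step 1: creating nodal domains}
For $z\in\mathcal S$, let $\xi_z$ be independent variables, equal to $1$ or $-1$ with probability $p/2$ each, and to $0$ otherwise. Put
\[
v_1=\frac2\beta\sum_{z\in\mathcal S}\xi_zK_z .
\]
Call $z$ \emph{selected} if $\xi_z\neq0$, and \emph{isolated} if in addition no other selected point lies within distance $\Lambda h$. There are $(1+o(1))pn$ selected points. Since $p\Lambda^d\to0$, at least $pn/2$ of them are isolated.

Fix $z_0\in\mathcal Z$. On $B(z_0,Rh)$, consider the terms of $v_1$ with $\dist(z,z_0)>\Lambda h$. By (\ref{K2}) and (\ref{cross}), each is $O(\Lambda^{-(d-1)/2})$, and their total variance is $O(h^\epsilon)$. By Bernstein's inequality, their sum is $o(1)$, uniformly on all these balls. Hoeffding's inequality, conditionally on the selected set, and (\ref{K3}) also give
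\[
\|(h^2\Delta+1)v_1\|_\infty\leq h^{(d+1)/2}\sqrt{pn}\,|\log h| .
\]
Fix a realisation with all these properties.

\paragraph{Step 2: bounding the local size from below}
Let $\mathcal S^+$ be the union of $\mathcal S$ and of the points of $\mathcal Z$ within $\Lambda h$ of a selected point. It has $O(n)$ elements. Fix $J>d/\epsilon$. For each $z\in\mathcal S^+$, choose a frame $\iota$ and set $z_l=\exp_z(h\iota y_l)$, with $y_1,\dots,y_J$ as in (\ref{posdef}). With independent standard Gaussian coefficients, define
\[
v_2=\sqrt p\sum_{z\in\mathcal S^+}\sum_{l=1}^J\zeta_{z,l}K_{z_l},\qquad u=u_0+v_1+v_2 .
\]
By (\ref{cross}), $v_2$ has variance $O(h^\epsilon)$ at every point. Together with (\ref{K3}), this gives
\[
\|v_2\|_\infty=o(1),\qquad\|(h^2\Delta+1)v_2\|_\infty\leq h^{(d+1)/2}\sqrt{pn}\,|\log h| .
\]

Put $a=h^\epsilon\sqrt p$. If $z\in\mathcal Z\setminus\mathcal S^+$, then $\sup_{B(z,Rh)}|u|\geq1-o(1)$. If $z\in\mathcal S^+$, condition on all the coefficients except $\zeta_{z,1},\dots,\zeta_{z,J}$. By (\ref{K1}) and (\ref{posdef}), the vector $(u(z_l)/\sqrt p)_{l\leq J}$ has a bounded conditional density. So $\max_l|u(z_l)|<a$ has probability $O(h^{\epsilon J})$. Summing over $z$, we can choose a realisation for which
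\[
\sup_{B(x,(R+1)h)}|u|\geq a\quad\text{for all }x,\qquad\|(h^2\Delta+1)u\|_\infty\leq2h^{k+\epsilon}|\log h|\,a .
\]

\paragraph{Step 3: changing the metric}
Theorem \ref{crit} applies with $q_h=0$, and gives a metric $g_h\to g$ and an eigenfunction $\tilde u$. If $z$ is isolated, then on $B(z,Rh)$
\[
\Big|u-\frac2\beta\xi_z\Gamma\big(\dist(\cdot,z)/h\big)\Big|\leq1+o(1).
\]
By (\ref{close}), the same holds for $\tilde u$ on $\overline B(z,\varrho h)$. Since $\beta\leq1$, the function $\xi_z\tilde u$ is positive at $z$ and negative on $\partial B(z,\varrho h)$. These balls are disjoint, and there are at least $pn/2>h^{-\gamma}$ of them if $\epsilon$ is small enough.

Let $\mathcal O_N'$ be the set of metrics having a simple eigenvalue $\lambda^2>N$ with the following property: there are more than $\lambda^\gamma$ disjoint embedded closed balls such that the eigenfunction has a strict sign on the boundary of each ball, and takes the opposite sign inside it. This set is open, and we have proved that it is dense. Each such ball contains a nodal domain. For $g\in\bigcap_N\mathcal O_N'$, we thus have $\mathcal N_j>\lambda_j^\gamma$ for infinitely many simple eigenvalues. Since $\gamma>d\alpha$, Weyl's law finishes the proof.
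\end{proof}

\end{document}
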